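# The Boundary of Chaos for Real Cubic Maps is a Simple Arc

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

We show that the real cubic maps which lie on the border between zero and positive topological entropy form a simple arc. The same argument gives a dichotomy for positive entropy: a locus of constant entropy either has interior points or is a simple arc, and the first alternative occurs for only countably many entropies. This answers, for cubic maps, two questions of Bruin and van Strien on local connectivity. It also proves their contractibility conjecture in degree three, apart from these countably many levels. Nothing is claimed in higher degree.

Section 2 fixes notation and quotes three known theorems. Section 3 describes the problem and states the results. Sections 4 and 5 compare cubic maps with stunted sawtooth maps. Sections 6 and 7 construct cut points, and Section 8 assembles them into an arc.

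The method comes from Dawson, Galeeva, Milnor and Tresser [DGMT]. On a *bone* only one critical point is free, so that the monotonicity of the stunted sawtooth family, combined with rigidity, pins a map down. They use this to build a cell structure on parameter space. Here it is used as follows:

*no hyperbolic maps ⇒ a bone meets the locus at most once ⇒ dense cut points ⇒ simple arc.*

## 2. The Parameter Triangle and Rigidity.

A *cubic map* is a real polynomial $f$ of degree three which carries $I=[0,1]$ into itself, permutes the endpoints, and has critical points $c_1\le c_2$ in $I$. Fix one of the two shapes $+-+$ or $-+-$. Everything below applies to both.

The critical values $v_j=f(c_j)$ identify these maps with a closed triangle $T$ (compare [DGMT, §2]). One side consists of monotone maps. On each of the other sides $E_j$, the value $v_j$ is an endpoint of $I$. These two sides meet at the *corner*, where the entropy $h$ equals $\log 3$. The function $h$ is continuous on $T$, and its level sets are called *isentropes*.

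A point is *precritical* if its orbit, starting at time zero, contains a critical point. The *kneading data* are the signs of the numbers $f^n(c_i)-c_j$ for $n\ge1$. A critical point is *attracted* if its orbit converges to a non-repelling cycle. The map is *hyperbolic* if both critical orbits converge to attracting cycles. The entropy is constant near a hyperbolic map.

A cubic map has no wandering intervals, and each non-repelling cycle has a critical point in its immediate basin [dMvS]. Call $f$ *non-trivial* if it has a cycle of period greater than two. For such a map the boundary orbits are repelling, and no interior point shares their itineraries. For otherwise a whole open end lap would have such an itinerary. Since the image of an end lap contains the image of the middle lap, all periods would then be at most two.

**Connectedness Theorem** [MT]. *Every isentrope in $T$ is connected.*

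Since $T$ is compact, the preimage of any interval under $h$ is then connected.

**Thurston's Theorem** (see [DGMT, §5], [MT]). *A bimodal map whose two turning values are precritical has the kneading data of a cubic map.*

**Rigidity Theorem.** *Let $f,g\in T$ be non-trivial maps with the same kneading data. Suppose either that neither has an attracted critical point, or that both have just one, with the same index, and that the two limiting cycles have the same period and multiplier. Then $f=g$.*

Such maps are topologically conjugate on $I$. They are therefore quasisymmetrically conjugate, by Kozlovski, Shen and van Strien [KSS] if there is no neutral cycle, and by Clark and van Strien [CvS] in general. The usual pullback argument gives a quasiconformal conjugacy which is conformal off the Julia set. This is affine, since there are no invariant line fields [Sh]. (Compare [BvS2, §3].)

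## 3. The Problem.

**Definition.** The *boundary of chaos* is the set $\{h=0\}\cap\overline{\{h>0\}}$.

MacKay and Tresser [MaT] described its combinatorics for bimodal maps. Bruin and van Strien [BvS2] proved that it is connected, as are all isentropes, in every degree. (See also Kozlovski [K].) Clark and Trejo [CT] proved local connectivity of the corresponding boundary in spaces of smooth maps.

Connected sets can be very wild. The possibility of a non-locally connected isentrope is mentioned in passing in [DGMT], and examples of degree at least five were found in [BvS1]. Bruin and van Strien leave the following questions open.

- Is there any locally connected isentrope? (See [BvS2, §1.1]. We disregard the single point $h=\log3$.)
- Can an isentrope fail to be locally connected when $e^h$ is not algebraic? (See [BvS1].)

They also conjecture that isentropes are contractible [BvS2]. We will prove the following.

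**Theorem 1.** *The boundary of chaos is a simple arc from $E_1$ to $E_2$, which meets $\partial T$ only at its ends. The set of cubic maps of entropy zero is a closed topological disk.*

**Theorem 2.** *For $0<h_0<\log3$ the following are equivalent.*

*(a) The $h_0$-isentrope is a simple arc.*

*(b) It has no interior points.*

*(c) It contains no hyperbolic map.*

*They hold whenever $e^{h_0}$ is not an algebraic integer.*

Thus for cubic maps the first question has answer yes, and the second has answer no.

## 4. Addresses and Stunted Sawtooth Maps.

Let $S:I\to I$ be the map of our shape with slopes $\pm3$ and turning points $\hat c_j=j/3$. For $a=(a_1,a_2)\in[0,1]^2$ with $a_1+a_2\ge1$, define the *plateaus*
$$P_j(a)=\{x:\ |x-\hat c_j|\le (1-a_j)/3\}.$$
The *stunted sawtooth map* $S_a$ is the continuous map which is constant on each plateau and equals $S$ elsewhere. Its value on $P_j$ is called the *height* of $P_j$. Its entropy $H(a)$ is continuous, and non-decreasing in each coordinate [DGMT], [MT]. We write $a\le a'$ if $a_j\le a_j'$ for both $j$.

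Let $f$ be a non-trivial cubic map. The *address* $\hat x$ of $x\in I$ is the point whose itinerary under $S$ agrees with that of $x$ under $f$, up to and including the first visit to a critical point, if there is one. Let $u(f)=(u_1,u_2)$ be the parameter whose plateaus have heights $\hat v_1,\hat v_2$. Thus $u_j$ is $\hat v_j$ or $1-\hat v_j$, according as $c_j$ is a maximum or a minimum. Call a number *triadic* if it lies in $(0,1)$ and has the form $k/3^n$.

**Lemma 1.**

*(a) The address is a non-decreasing function of $x$. If $x$ is not critical, then $f(x)$ has address $S(\hat x)$, and $\hat x$ is not interior to a plateau of $u(f)$.*

*(b) The address is triadic exactly when $x$ is precritical. It is rational if the orbit of $x$ converges to a cycle. It is continuous in $(f,x)$ wherever $x$ is not precritical.*

*(c) The point $u(f)$ determines the kneading data, and $h(f)=H(u(f))$.*

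*(d) Along $E_2$ we have $u_2=1$, and $u_1$ is non-decreasing towards the corner. The same holds with the indices interchanged.*

**Proof.** Parts (a) and (b) follow from the definition. For the last clause of (a), note that on the two laps adjacent to $c_j$ no value of $f$ lies beyond $v_j$. For (c) and (d) see [DGMT, §§4, 7] and [MT]. ∎

**Definition.** A plateau is *trapped* if some forward iterate of $S_a$ carries it into a plateau. The parameter $a$ is *trapped* if both plateaus are.

The orbit of a height follows $S$ until it first meets a plateau. Hence $P_j$ is trapped whenever $a_j$ is triadic.

If $a$ is trapped or rational, then both heights have finite orbits, so that $S_a$ is a Markov map. In that case $e^{H(a)}$ is an algebraic integer, and if $H(a)=0$ then $S_a$ has only finitely many periods.

**Lemma 2.** *Suppose that a non-repelling cycle of the non-trivial map $f$ contains no critical point. Then there are a critical point $c_j$ in its immediate basin, and a point $q$ of the cycle in the closure of the same basin interval, such that $v_j$ has the address of $f(q)$ and $\hat q$ is an endpoint of $P_j(u(f))$. If $c_i$ converges to this cycle, then $P_i(u(f))$ is trapped.*

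**Proof.** Take an interval $B$ of the immediate basin which contains a critical point, and let $q_0\in\overline B$ belong to the cycle. Points of $B$ near $q_0$ have address $\hat q_0$. Let $z\in B$ be the endpoint of the interval of such points, on the side of the critical point.

The address is locally constant at every non-precritical point of $B$, so $z$ is precritical. Let $c_j=f^k(z)$ be the last critical point in its orbit, and put $q=f^k(q_0)$. All points strictly between $q$ and $c_j$ have address $\hat q$. Since $v_j$ is not precritical, it follows by continuity that $\hat v_j=S(\hat q)$. As $q$ lies in a lap adjacent to $c_j$, this makes $\hat q$ an endpoint of $P_j$.

Finally, if $c_i$ converges to the cycle, then either $v_i$ is precritical or some point of its orbit has address $\hat q$. ∎

**Lemma 3.** *If a trapped parameter has entropy $h_0>0$, then so does some hyperbolic cubic map.*

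**Proof.** For a trapped parameter, let $m_i\ge0$ be the first time at which the orbit of the $i$-th height meets a plateau, say $P_{j(i)}$. Choose $a$ with $H(a)=h_0$ so that $m_1+m_2$ is minimal. Define $a^*$ by moving the $i$-th height, within its lap of $S^{m_i}$, until $S^{m_i}$ carries it to $\hat c_{j(i)}$.

Move along the straight segment from $a$ to $a^*$. By linearity, at every point of it other than $a$, the map $S^{m_i}$ carries the $i$-th height into the *interior* of $P_{j(i)}$. Hence, near such a parameter, all points close to the ends of the plateaus fall into open plateaus. So the set of points whose orbits avoid the open plateaus is locally constant, and therefore $H$ is locally constant.

By continuity $H=h_0$ along the segment. In particular the plateaus never touch, for then $H$ would vanish. By minimality, neither orbit meets a plateau before its time $m_i$.

Thus for $a^*$ the orbits of $\hat c_1,\hat c_2$ form a finite set which meets the plateaus only at their centers. Interpolating $S_{a^*}$ linearly between these points and $\partial I$, we obtain a bimodal map with precritical turning values. Thurston's Theorem gives a cubic map $f$ with $u(f)=a^*$. It has entropy $h_0$, and it is hyperbolic since each critical orbit contains a periodic critical point. ∎

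## 5. Thin Sets.

From now on $Y\subset T$ will denote one of the following sets.

**(A)** An isentrope with $0<h_0<\log3$ which contains no hyperbolic map.

**(B)** The set of maps whose periods are exactly the powers of two. These maps have entropy zero.

In both cases all maps in $Y$ are non-trivial.

**Lemma 4.** *If $f,g\in Y$, then no trapped parameter $a$ satisfies $u(f)\le a\le u(g)$. In Case (B) no rational parameter does so either. Furthermore, each map in $Y$ has at most one attracted critical point.*

**Proof.** In Case (A) such a parameter would have $H(a)=h_0$, contradicting Lemma 3.

In Case (B) it would have $H(a)=0$, and hence only finitely many periods. But a non-critical cycle of $f$ of period $2^k$ has addresses which form a cycle of $S$, of period $2^k$ or $2^{k-1}$. By Lemma 1(a) this cycle avoids the open plateaus of $u(f)$, and hence those of $a$. It is therefore a cycle of $S_a$, which is impossible for large $k$.

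Now suppose that both critical points of $f\in Y$ are attracted. In Case (B) this makes $u(f)$ rational, which has been excluded. In Case (A), one of them converges to a neutral cycle, since $f$ is not hyperbolic. The other is then either periodic, or converges to a cycle without critical points. By Lemma 2 the parameter $u(f)$ is trapped, which has also been excluded. ∎

Call a number $r$ *trapping* if $P_1(r,t)$ is trapped for every $t$. Triadic numbers are trapping. So is $u_1(f)$ whenever $c_1$ is the only attracted critical point of $f$. In fact, either $c_1$ is periodic, or by Lemma 2 the $S$-orbit of the first height returns to the first plateau.

**Lemma 5.** *Let $f,g\in Y$ and $u_1(f)\le r\le u_1(g)$, with $r$ trapping. Then $u_2(f)\ge u_2(g)$. In particular, if $u_1(f)=u_1(g)=r$, then $u(f)=u(g)$.*

**Proof.** Otherwise choose a triadic $t$ between $u_2(f)$ and $u_2(g)$. Then $(r,t)$ is trapped, contradicting Lemma 4. ∎

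Here and below, the roles of the two critical points can be interchanged.

## 6. Bones as Cut Points.

By a *bone* we mean a locus $u_j=r$ with $r$ triadic. This includes the bones of [DGMT], on which $c_j$ is periodic. It also includes the curves on which $c_j$ eventually maps to the other critical point.

**Lemma 6.** *Suppose that $p\in Y$ lies on the bone $u_1=r$. Then $p$ is the only point of $Y$ on this bone, and the two sets*
$$L=\{g\in Y: u_1(g)<r\},\qquad R=\{g\in Y: u_1(g)>r\}$$
*are open in $Y$.*

**Proof.** By Lemma 5, any other such point has the kneading data of $p$. If $c_1$ is periodic, then both maps have a superattracting cycle of the same period, and $c_2$ is not attracted. If $c_1$ maps to $c_2$, then by Lemma 4 neither critical point is attracted. In both cases the Rigidity Theorem gives uniqueness.

If $L$ or $R$ is not open, we can find maps $g_k\to g$ in $Y$, with $r'=u_1(g)\ne r$, so that $r$ lies in the closed interval between $r'$ and $u_1(g_k)$. Then $u_1$ is discontinuous at $g$. By Lemma 1(b) we have $g^m(v_1)=c_j$ for some $j$ and some minimal $m\ge0$.

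Take $k$ large. Then $S^m$ is affine, with slope $\pm3^m$, on the interval between the addresses $\hat v_1(g)$ and $\hat v_1(g_k)$. It carries the first to $\hat c_j$, and the second to a point $y_k$ in an open lap adjacent to $\hat c_j$. Hence
$$z=S^m(\hat v_1(p))$$
lies between $\hat c_j$ and $y_k$, with $z\ne\hat c_j$. It is the address of the non-critical point $p^m(v_1)$. By Lemma 1(a),
$$z\ \text{ is not interior to }\ P_j(u(p)).\tag{1}$$

*Case $j=2$.* The point $v_2$ is not precritical for $g$, since otherwise both critical points would be attracted. Therefore
$$u_2(g_k)\to u_2(g)\qquad\text{and}\qquad S(y_k)\to\hat v_2(g).$$
Thus the $y_k$ accumulate only at the ends of $P_2(u(g))$, and $z$ belongs to this plateau. Since $S(z)$ is triadic while $\hat v_2(g)$ is not, $z$ is an interior point. Comparing with (1), we find that $u_2(p)>u_2(g)$.

For large $k$, both $g$ and $g_k$ now have second coordinate smaller than $u_2(p)$. One of them has first coordinate at most $r$. This contradicts Lemma 5.

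*Case $j=1$.* Now $g$ has a superattracting cycle of period $m+1$. Its continuation for $g_k$ attracts $c_1$, but not $c_2$. It does not contain $c_1$, since $u_1(g_k)\ne r'$. By Lemma 2, the point $y_k$ is an endpoint of $P_1(u(g_k))$. In other words, the convex function
$$\phi(t)=3^m|t-r'|-(1-t)/3$$
vanishes at $t=u_1(g_k)$. It is negative at $r'$.

The number $u_1(g_k)$ is not triadic, so $r$ lies strictly between these two values, and $\phi(r)<0$. This says that $z$ is interior to $P_1(u(p))$, contradicting (1). ∎

## 7. Windows.

Suppose that $f\in Y$ has an attracting cycle. By Lemma 4 its basin contains just one critical point, say $c_1$. So the return map to a component of the complex immediate basin has degree two.

By quasiconformal surgery, symmetric about the real axis, we can replace this return map by the Blaschke product $z(z+\lambda)/(1+\lambda z)$. (Compare [M], [BvS2, §3].) This yields a continuous path
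$$J=\{f_\lambda:\ -1<\lambda<1\}\subset T$$
through $f$. The cycle of $f_\lambda$ has multiplier $\lambda$, and outside its basin $f_\lambda$ is conjugate to $f$. The entropy and the set of periods are therefore constant on $J$, so that $J\subset Y$. We call $J$ a *window*. Its point $f_0$ lies on a bone.

**Lemma 7.** *Every window is an open subset of $Y$, homeomorphic to an open interval.*

**Proof.** Let $g\in Y$ be close to $f_\lambda$. The cycle persists, with multiplier $\mu$ close to $\lambda$, and it attracts $c_1$ but not $c_2$. Let $q$ be its point in the basin interval which contains $c_1$. By Lemma 2, or trivially if $\mu=0$, the point $v_1$ has the address of $g(q)$.

This address depends only on the laps visited by the cycle. If $\lambda\ne0$, these do not change near $f_\lambda$. If $\lambda=0$, only the side of $c_1$ on which $q$ lies can change, and this is determined by the sign of $\mu$.

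Thus $u_1(g)=u_1(f_\mu)$, and this number is trapping. By Lemma 5 we have $u(g)=u(f_\mu)$, and the Rigidity Theorem gives $g=f_\mu$. Finally, the multiplier is a continuous inverse to $\lambda\mapsto f_\lambda$. ∎

(A closely related use of maps with just one attracted critical point occurs in [K].)

**Lemma 8.** *Every non-degenerate continuum $Z\subset Y$ meets a bone or a window.*

**Proof.** If $Z$ meets no bone, then none of the functions $f^n(c_i)-c_j$ vanishes on $Z$, so the kneading data are constant on $Z$. If it meets no window, then each of its maps has either no attracted critical point, or just one, with limiting multiplier $\pm1$. By the Rigidity Theorem, there is at most one map of the first kind, and at most one of the second kind for each index, period and sign. Thus $Z$ is countable, which is absurd. ∎

## 8. Cut Points and Simple Arcs.

We say that $p$ *separates* $e_1$ from $e_2$ in a space $X$ if $X\smallsetminus\{p\}$ is the disjoint union of two open sets, one containing $e_1$ and the other $e_2$. For the facts about continua used in the next proof, see [W].

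**Lemma 9.** *Let $e_1\ne e_2$ be points of a metric continuum $X$. Suppose that every non-degenerate subcontinuum contains a point which separates $e_1$ from $e_2$ in $X$. Then $X$ is a simple arc from $e_1$ to $e_2$.*

**Proof.** If $X$ is not locally connected, it contains pairwise disjoint continua $Z_k$ which converge to a non-degenerate continuum $Z$. Applying the hypothesis to three disjoint subcontinua of $Z$, we find three separating points in $Z$. Among any three points which separate $e_1$ from $e_2$, one separates the other two. That point must belong to $Z_k$ for all large $k$, contradicting disjointness.

Thus $X$ is locally connected, and so contains an arc from $e_1$ to $e_2$. This arc contains all the separating points. These are dense, since every non-empty open subset of $X$ contains a non-degenerate continuum. Hence the arc is all of $X$. ∎

In Case (A) let $X=Y$. This is a continuum by the Connectedness Theorem.

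In Case (B) let $X$ be the boundary of chaos. The closed sets $\{h=0\}$ and $\overline{\{h>0\}}$ are connected and cover $T$. Since the triangle is unicoherent, their intersection $X$ is a continuum.

We check that $X\subset Y$ in this case also. A map of entropy zero has only powers of two as periods, while a map of positive entropy has all of these periods. Under a $C^1$ limit, cycles of period $2^{k+1}$ accumulate on a cycle of period $2^{k+1}$ or $2^k$ [BH]. So a map in $X$ has all powers of two as periods.

The entropy runs from $0$ to $\log3$ along each $E_j$, so in both cases $X$ meets $E_j$. Let $e_j$ be the point of $X\cap E_j$ which is farthest from the corner.

**Lemma 10.** *The continuum $X$ is a simple arc from $e_1$ to $e_2$.*

**Proof.** By Lemmas 8 and 9, it suffices to show that every point of $Y\smallsetminus\{e_1,e_2\}$ which lies on a bone or in a window separates $e_1$ from $e_2$ in $Y$. (Each non-degenerate continuum contains a smaller one which avoids $e_1$ and $e_2$.)

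First let $p\ne e_1,e_2$ lie on the bone $u_1=r$, and let $L,R$ be as in Lemma 6. Evidently $e_1\in R$. We must show that $e_2\in L$.

If $u_2(p)<1$, this follows from Lemma 5, since $u_2(e_2)=1$. If $u_2(p)=1$, then $p\in E_2$ and $u(p)$ is rational. So we are in Case (A), and $p\in X$. Lemma 1(d) gives $u_1(e_2)\le r$, and equality would force $e_2=p$ by Lemma 6. Thus $p$ separates $e_1$ from $e_2$.

Next let $J$ be a window, say with $c_1$ attracted. It is disjoint from $E_1$. If it meets $E_2$, then it lies in $E_2$ and $u(f_0)$ is rational. We are then in Case (A), and $J$ is an open subinterval of $X\cap E_2$, which cannot contain the extreme point $e_2$. Hence $J$ contains neither $e_1$ nor $e_2$.

By the first part, $Y\smallsetminus\{f_0\}=L\sqcup R$ with $e_2\in L$ and $e_1\in R$. Each half of $J\smallsetminus\{f_0\}$ lies in $L$ or in $R$. If both lay in the same set, then by Lemma 7 the other set would be open and closed in $Y$. This is impossible, since $X$ is connected.

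Suppose, to fix ideas, that the half $\lambda<0$ lies in $L$. For $\lambda<0$ the two sets
$$L\smallsetminus\{f_\mu:\lambda\le\mu\le0\}\qquad\text{and}\qquad R\cup\{f_\mu:\mu>\lambda\}$$
are disjoint and open, with union $Y\smallsetminus\{f_\lambda\}$. So $f_\lambda$ separates $e_1$ from $e_2$. The case $\lambda>0$ is symmetric. ∎

**Proof of Theorem 1.** By Lemma 10 the boundary of chaos $X$ is an arc from $e_1$ to $e_2$. It misses the side of monotone maps.

Suppose that $f,g\in X\cap E_1$. By the statement about rational parameters in Lemma 4, the numbers $u_2(f)$ and $u_2(g)$ are equal and irrational. Neither critical point is attracted, so $f=g$ by rigidity. The same argument applies to $E_2$. Thus $X$ meets $\partial T$ only at its ends, and divides $T$ into two closed disks.

The set $\{h>0\}$ is open and closed in $T\smallsetminus X$. It contains the corner and misses the monotone maps, so it is one of the two components. Its complement $\{h=0\}$ is the closure of the other. ∎

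**Proof of Theorem 2.** Clearly (a) implies (b). Since the entropy is constant near a hyperbolic map, (b) implies (c). By Lemma 10, (c) implies (a).

Finally, a non-trivial hyperbolic map $f$ has $u(f)$ rational, so that $e^{h(f)}=e^{H(u(f))}$ is an algebraic integer. ∎

**Remark.** The essential point is Lemma 4: along our loci, at most one critical point is attracted. With three or more critical points, two of them can converge to the same neutral cycle while a third makes $e^h$ transcendental. The present argument does not cover that situation.

## References.

[BH] L. Block and D. Hart, "The bifurcation of periodic orbits of one-dimensional maps", *Ergodic Theory Dynam. Systems* **2** (1982) 125–129.

[BvS1] H. Bruin and S. van Strien, "On the structure of isentropes of polynomial maps", *Dynamical Systems* **28** (2013); arXiv:1303.0497.

[BvS2] H. Bruin and S. van Strien, "Monotonicity of entropy for real multimodal maps", *J. Amer. Math. Soc.* **28** (2015) 1–61.

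[CT] T. Clark and S. Trejo, "The boundary of chaos for interval mappings", *Proc. London Math. Soc.* **121** (2020).

[CvS] T. Clark and S. van Strien, "Quasisymmetric rigidity in one-dimensional dynamics", arXiv:1805.09284.

[DGMT] S. P. Dawson, R. Galeeva, J. Milnor and C. Tresser, "A monotonicity conjecture for real cubic maps", in *Real and Complex Dynamical Systems*, Kluwer, 1995; arXiv:math/9310235.

[dMvS] W. de Melo and S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.

[K] O. Kozlovski, "On the structure of isentropes of real polynomials", *J. London Math. Soc.* **100** (2019); arXiv:1901.06906.

[KSS] O. Kozlovski, W. Shen and S. van Strien, "Rigidity for real polynomials", *Ann. of Math.* **165** (2007) 749–841.

[M] J. Milnor, "Hyperbolic components" (with an appendix by A. Poirier), *Contemp. Math.* **573** (2012).

[MaT] R. S. MacKay and C. Tresser, "Boundary of topological chaos for bimodal maps of the interval", *J. London Math. Soc.* **37** (1988) 164–181.

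[MT] J. Milnor and C. Tresser, "On entropy and monotonicity for real cubic maps", *Comm. Math. Phys.* **209** (2000) 123–178.

[Sh] W. Shen, "On the measurable dynamics of real rational functions", *Ergodic Theory Dynam. Systems* **23** (2003) 957–983.

[W] G. T. Whyburn, *Analytic Topology*, Amer. Math. Soc., 1942.
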